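\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha_0}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\dcup}{\mathbin{\dot\cup}}

\title{A near-linear Chv\'atal--Erd\H{o}s theorem\\ for digraphs of given independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha_0(D)$ be the largest size of a vertex set spanning no arc of a digraph $D$. A question going back to Jackson and Ordaz, and restated by K\"uhn and Osthus, asks whether there is a function $f_0$ such that every $f_0(a)$-strongly connected digraph with $\alpha_0(D)\le a$ is Hamiltonian. We prove that this holds with $f_0(a)=O(a\log a)$, which is optimal up to the logarithmic factor. More generally, connectivity $O(a\log a+r)$ gives a Hamilton cycle through any $r$ arcs that form disjoint paths. The theorem strengthens a recent result of Li and Ning, who required connectivity $O(a(\log a)^4/(\log\log a)^2)$ and the more restrictive hypothesis that every $a+1$ vertices span a directed $2$-cycle.
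\end{abstract}

\section{Introduction}

Digraphs are finite, have no parallel arcs and, unless we say otherwise, have no loops. Directed $2$-cycles are allowed. Paths and cycles in digraphs are always directed. A digraph is \emph{Hamiltonian} if some cycle passes through all its vertices. It is \emph{$k$-strongly connected}, or \emph{$k$-strong}, if it has more than $k$ vertices and remains strongly connected after the deletion of any fewer than $k$ of them. The largest such $k$ is denoted by $\kappa(D)$.

Chv\'atal and Erd\H{o}s~\cite{CE} proved that a graph on at least three vertices is Hamiltonian whenever its connectivity is at least its independence number. The search for a directed version is surveyed in~\cite{JO,KO}. It involves two main parameters. A vertex set of a digraph $D$ is \emph{independent} if it spans no arc, and $\al(D)$ is the largest size of such a set. The parameter $\alpha_2(D)$ is the largest size of a set spanning no $2$-cycle. For $i\in\{0,2\}$, let $f_i(a)$ be the least $k$, if there is one, such that every $k$-strong digraph with $\alpha_i(D)\le a$ is Hamiltonian. We have $\al(D)\le\alpha_2(D)$, and the complete bipartite digraph with parts of sizes $a-1$ and $a$ is not Hamiltonian. Hence
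\begin{equation}\label{eq:lower}
a\le f_2(a)\le f_0(a)\qquad(a\ge2).
\end{equation}

Most of the known results concern $f_2$, for which Jackson and Ordaz~\cite{JO} conjectured the bound $a+1$. Jackson~\cite{Jackson} showed that $f_2(a)\le2^a(a+2)!$. Ai and Shi~\cite{AiShi} obtained a cubic and then a quadratic bound, and Li and Ning~\cite{LN} proved that
\[
f_2(a)=O\!\left(\frac{a(\log a)^4}{(\log\log a)^2}\right).
\]
All these proofs work inside the undirected graph formed by the $2$-cycles, whose paths can be traversed in either direction. A bound on $\alpha_2$ is a strong assumption: an oriented graph of order $n$, for instance, has $\alpha_2=n$.

K\"uhn and Osthus~\cite{KO} regard $\al$ as probably the more natural parameter. They ask whether $f_0$ exists at all \cite[Question~9]{KO}, a problem already discussed in~\cite{JO}. Camion's theorem~\cite{Camion} gives $f_0(1)=1$. For $\al(D)\le2$, Chen and Manalastas~\cite{CM} found a Hamilton path in every strongly connected digraph. Recently Gerke, Guo, Gutin, Hao, Veeranonchai and Yeo~\cite{GGG} found, when the underlying graph is $2$-connected, an oriented Hamilton cycle with at most five backward arcs. We know of no published upper bound on $f_0(a)$ for any $a\ge2$. We answer the question with a bound that is within a logarithmic factor of \eqref{eq:lower}.

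\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every integer $a\ge2$, every digraph $D$ with $\al(D)\le a$ and $\kappa(D)\ge Ca\log a$ is Hamiltonian. Thus
\[
a\le f_0(a)\le \lceil Ca\log a\rceil .
\]
\end{theorem}

Logarithms are natural. We prove the following stronger statement, in which arcs can be prescribed at linear cost.

\begin{theorem}\label{thm:forest}
There is an absolute constant $C$ with the following property. Let $a\ge2$ and $r\ge0$ be integers, and let $D$ satisfy $\al(D)\le a$ and $\kappa(D)\ge C(a\log a+r)$. Then every family of vertex-disjoint paths of $D$ with at most $r$ arcs in total is contained in a Hamilton cycle.
\end{theorem}

Thomassen~\cite{Thomassen} proved that a $4$-strong semicomplete digraph has a Hamilton path from any vertex to any other. Theorem~\ref{thm:forest} gives an analogue for every independence number.

\begin{corollary}\label{cor:connected}
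There is an absolute constant $C'$ such that, if $a\ge2$, $\al(D)\le a$ and $\kappa(D)\ge C'a\log a$, then $D$ has a Hamilton path from $x$ to $y$ for all distinct vertices $x,y$.
\end{corollary}

By \eqref{eq:lower}, Theorem~\ref{thm:main} also improves the bound of Li and Ning to $f_2(a)=O(a\log a)$. We do not prove the exact conjecture $f_2(a)\le a+1$, and we do not know whether $f_0(a)=O(a)$. The logarithm enters our proof only through Lemma~\ref{lem:dominate}. It cannot be removed from that lemma, because there are tournaments with logarithmic domination number~\cite{Erdos}.

\medskip\noindent\textbf{Proof sketch of Theorem~\ref{thm:main}.}
The plan is to fix some disjoint paths, to find a cycle factor in which every cycle contains one of them, and to merge the cycles by exchanging pairs of arcs.

The cycle factor comes from the topological Hall theorem. To apply it, we show that a complex of directed forests is highly connected when $\al$ is small. The resulting Lemma~\ref{lem:factor} needs every independent set $I$ outside the fixed paths to have $|I|$ outneighbours among their first vertices. It also needs the connectivity to exceed the number of fixed paths, but it does not count paths that may be left out of the factor. The cycles are merged by a network of switches built in advance, with a bounded number of vertices per path (Lemma~\ref{lem:network}).

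A suitable set of $O(a\log n)$ first vertices exists in every digraph of order $n$, so the main task is to remove the dependence on $n$. We first shrink $D$ to a highly connected core and cover the rest by at most $a$ paths. Almost every vertex of the core lies in a minimum separator. This forces enough order on the core to find at most $a$ \emph{ladders}. These are paths with many optional arcs attached, and deleting a ladder costs only one unit of connectivity. The optional arcs provide enough first vertices for all but $a^{O(1)}$ vertices of the core (Lemma~\ref{lem:reservoir}). Then $O(a\log a)$ further first vertices suffice.

Several ingredients have precedents. Complexes of directed forests were studied by Kozlov~\cite{Kozlov} and Engstr\"om~\cite{Engstrom}, and complexes of acyclic digraphs by Bj\"orner and Welker~\cite{BW} and Hultman~\cite{Hultman}. K\"uhn, Lapinskas, Osthus and Patel~\cite{KLOP} used dominating sets of logarithmic size and covering edges to build Hamilton cycles in highly connected tournaments. The way our optional arcs are absorbed resembles both their covering edges and the retained edges of~\cite{LN}. Ai and Shi~\cite{AiShi} also complete a small set of protected arcs to a cycle factor. Small separations in digraphs of bounded independence number were studied by Fradkin and Seymour~\cite{FS}.

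\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelim} contains notation and preliminary results. Sections~\ref{sec:factor}, \ref{sec:network} and~\ref{sec:ladders} are independent of one another. They deal with the cycle factor, the switches and the ladders, respectively. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

For a vertex set $X$, let $N^+(X)$ be the set of heads of arcs with tail in $X$, and let $N^-(X)$ be the set of tails of arcs with head in $X$. Two vertices are \emph{adjacent} if an arc joins them in some direction. A \emph{path system} is a family $\calP$ of vertex-disjoint paths, where a single vertex counts as a path. It has $|\calP|$ paths and vertex set $V(\calP)$. A \emph{path cover} is a spanning path system, and a \emph{cycle factor} is a spanning family of vertex-disjoint cycles. A path, or a single vertex, is \emph{$k$-attached} to a set $Q$ if its first vertex has at least $k$ inneighbours in $Q$ and its last vertex has at least $k$ outneighbours in $Q$.

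A \emph{separation} of $D$ is a partition $(A,Z,B)$ of $V(D)$ such that $A$ and $B$ are nonempty and no arc goes from $A$ to $B$. Its \emph{order} is $|Z|$. A digraph with more than $k$ vertices is $k$-strong exactly when all its separations have order at least $k$. In that case every vertex is $k$-attached to the whole vertex set, and deleting $s<k$ vertices leaves a $(k-s)$-strong digraph.

A separation is \emph{minimal} if every vertex of $Z$ has an inneighbour in $A$ and an outneighbour in $B$. Any separation can be made minimal by moving vertices, one at a time, from $Z$ to $A$ or to $B$. A vertex of an $h$-strong digraph is \emph{critical} if it lies in the set $Z$ of a separation of order $h$. Such a separation is necessarily minimal.

We use the theorems of Tur\'an and of Erd\H{o}s and Szekeres in the following forms; see~\cite{BM}.

\begin{theorem}\label{thm:turan}
\textup{(i)} A digraph with $n$ vertices and at most $dn$ adjacent pairs has an independent set of size at least $n/(2d+1)$.

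\textup{(ii)} If $\al(D)\le a$, then any $\binom{a+3}{3}$ vertices of $D$ include four pairwise adjacent ones.
\end{theorem}

We need the Gallai--Milgram theorem~\cite{GM} with control of both ends of the paths. This form is standard (see~\cite[Chapter~19]{BM}), and we recall its proof.

\begin{theorem}[Gallai--Milgram]\label{thm:GM}
If $\calP$ is a path cover of $D$ with more than $\al(D)$ paths, then $D$ has a path cover with $|\calP|-1$ paths whose first vertices are first vertices of $\calP$ and whose last vertices are last vertices of $\calP$. In particular, $D$ has a path cover with at most $\al(D)$ paths, and hence a path with at least $|V(D)|/\al(D)$ vertices.
\end{theorem}

\begin{proof}
We use induction on $|V(D)|$. Some arc $yz$ joins the last vertices of two paths. If the path ending at $z$ is a single vertex, append it to $y$. Otherwise let $x$ be the predecessor of $z$, delete $z$, and apply induction. Exactly one last vertex is lost, so $x$ or $y$ is still a last vertex. Append $z$ to $x$ if possible, and to $y$ otherwise.
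\end{proof}

Simplicial complexes are finite and contain the empty face. For a complex $\calK$, let $\eta(\calK)$ be the largest $j\in\{0,1,\dots,\infty\}$ such that $\widetilde H_i(\calK;\mathbb Q)=0$ for all $i\le j-2$. Thus $\eta(\{\emptyset\})=0$, and $\eta(\calK)=\infty$ if $\calK$ is a cone. We write $\calK[W]$ for the subcomplex induced by a vertex set $W$.

\begin{theorem}[Topological Hall theorem; Aharoni and Haxell~\cite{AH}, Meshulam~\cite{Meshulam}]\label{thm:hall}
Let the vertices of a complex $\calK$ be partitioned into classes $W_y$, $y\in V$. If
\[
\eta\Bigl(\calK\Bigl[\,\bigcup_{y\in Y}W_y\Bigr]\Bigr)\ge|Y|
\]
for every nonempty $Y\subseteq V$, then some face of $\calK$ contains exactly one vertex of each class.
\end{theorem}

\begin{theorem}[Quillen's fibre lemma; see~{\cite[Section~10]{Bjorner}}]\label{thm:quillen}
A simplicial map under which the preimage of every nonempty closed simplex is contractible is a homotopy equivalence.
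\end{theorem}

The last preliminary result provides a small set into which all independent sets can be matched. Its proof uses the Chernoff bound: a sum of independent Bernoulli variables with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$.

\begin{lemma}\label{lem:dominate}
Let $n\ge2$, and let $H$ be a digraph with at most $n$ vertices and $\al(H)\le a$. There is a set $T\subseteq V(H)$ with $|T|\le10^4a\log n$ such that $|N^+(I)\cap T|\ge|I|$ for every independent set $I\subseteq V(H)\setminus T$.
\end{lemma}

\begin{proof}
Consider the linear program that minimizes $\sum_v(w_v+z_v)$ subject to $0\le w_v\le1$, $z_v\ge0$ and
\[
\sum_{v\in N^+(I)}w_v+\sum_{v\in I}z_v\ge4|I|\qquad\text{for every nonempty independent set }I.
\]
Its dual has variables $y_I\ge0$ and $\pi_v\ge0$. Put $\ell(v)=\sum_{I\ni v}y_I$ and $m(v)=\sum_{I:\,v\in N^+(I)}y_I$. The dual maximizes $\sum_v(4\ell(v)-\pi_v)$ subject to $\ell(v)\le1$ and $m(v)\le1+\pi_v$ for all $v$.

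Given a dual solution, pick each $I$ independently with probability $y_I/10$. The vertices that lie in a picked set and have no inneighbour in a picked set form an independent set. For a given vertex $v$, these two conditions concern disjoint families of sets. So if $m(v)<5$, then both hold with probability at least
\[
\bigl(1-e^{-\ell(v)/10}\bigr)\bigl(1-m(v)/10\bigr)\ge\ell(v)/40 .
\]
Hence $\sum_{v:\,m(v)<5}\ell(v)\le40a$. A vertex with $m(v)\ge5$ contributes at most $0$ to the dual objective. Therefore the optimum is at most $160a$.

Fix an optimal primal solution and put $L=24\log n$. Let $T_0=\{v:z_v\ge2\}$, so that $|T_0|\le80a$. Let $T_1$ contain each vertex $v$ independently with probability $\min\{1,Lw_v\}$.

Consider a nonempty independent set $I$ disjoint from $T_0$. The total $w$-weight of $N^+(I)$ is at least $2|I|$. If $|I|$ vertices of $N^+(I)$ satisfy $Lw_v\ge1$, then $|N^+(I)\cap T_1|\ge|I|$ with certainty. Otherwise the remaining vertices of $N^+(I)$ have weight at least $|I|$. Then $|N^+(I)\cap T_1|$ has mean at least $L|I|$, and is less than $|I|$ with probability at most $n^{-3|I|}$.

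The probability that some $I$ fails is thus at most $\sum_{s\ge1}n^{-2s}\le1/3$. By Markov's inequality, $|T_1|\le320La$ with probability at least $1/2$. Some outcome therefore gives a set $T=T_0\cup T_1$ as required.
\end{proof}

\section{A cycle-factor lemma}\label{sec:factor}

A \emph{choice system} consists of a finite set $X$ and a finite set of \emph{options}. Each option $e$ has an \emph{owner} $o(e)\in X$ and a \emph{target set} $\tau(e)\subseteq X$. The option is \emph{free} if $\tau(e)=\emptyset$. A set $\sigma$ of options is \emph{acyclic} if the arcs from $o(e)$ to $x$, taken over all $e\in\sigma$ and $x\in\tau(e)$, form no cycle and no loop. For $X'\subseteq X$, let $\Delta(X')$ be the complex of those acyclic sets in which each element of $X'$ owns at most one option.

We shall apply the next lemma with $X'=X$ and with target sets of size at most one. The general form is needed for the induction.

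\begin{lemma}\label{lem:choice}
Consider a choice system on $X$ and a digraph $G$ with $V(G)\subseteq X$. Suppose that every element of $X\setminus V(G)$ owns a free option, and that for every arc $uv$ of $G$ some option has owner $u$ and target set $\{v\}$. Then
\[
\eta(\Delta(X'))\ge|X|-\al(G)\qquad\text{for every }X'\subseteq X.
\]
\end{lemma}

\begin{proof}
Put $d=|X|-\al(G)$. We use induction on $|X|+|X'|$.

Suppose first that $X'=\emptyset$. A free option is the apex of a cone structure on $\Delta(\emptyset)$. So we may assume that there is none, and then $V(G)=X$. Let $\calM$ be the complex on the ground set $X$ whose faces are the sets $o(\sigma)$ with $\sigma$ acyclic.

\begin{claim}\label{cl:equiv}
The map $o\colon\Delta(\emptyset)\to\calM$ is a homotopy equivalence.
\end{claim}

\begin{proof}
Let $S=o(\sigma)$ be a nonempty face of $\calM$, with $\sigma$ acyclic. Some $e\in\sigma$ has $\tau(e)\cap S=\emptyset$, since otherwise the arcs defined by $\sigma$ would contain a cycle or a loop inside $S$. Adding $e$ to an acyclic set whose owners lie in $S$ keeps it acyclic. So the preimage of the simplex $S$ is a cone with apex $e$, and Theorem~\ref{thm:quillen} applies.
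\end{proof}

For every arc $uv$ of $G$, the complex $\calM$ has the following property:
\begin{equation}\label{eq:arc}
S\in\calM\ \text{ and }\ v\notin S\quad\Longrightarrow\quad S\cup\{u\}\in\calM .
\end{equation}
Indeed, an option with target set $\{v\}$ can be added to any acyclic set in which $v$ owns nothing. By Theorem~\ref{thm:GM}, $G$ has a path cover with at most $\al(G)$ paths, and so with at least $d$ arcs. The case $X'=\emptyset$ therefore follows from the next claim.

\begin{claim}\label{cl:paths}
If a complex $\calM$ satisfies \eqref{eq:arc} for all arcs of a path system with $j$ arcs, then $\eta(\calM)\ge j$.
\end{claim}

\begin{proof}
This is trivial for $j=0$. Otherwise let $uv$ be the last arc of one of the paths. By \eqref{eq:arc}, the faces avoiding $v$ form a cone with apex $u$. If $v$ lies in no face, we are done. If it does, then $\calM$ is the union of this cone and the star of $v$, and these intersect in the link $\calM_v$ of $v$. Hence $\eta(\calM)=\eta(\calM_v)+1$ by the Mayer--Vietoris sequence. None of the other $j-1$ arcs is incident with $v$, so $\calM_v$ satisfies \eqref{eq:arc} for all of them. The claim follows by induction.
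\end{proof}

Now suppose that $u\in X'$. Put $\calK=\Delta(X'\setminus\{u\})$ and $\calK'=\Delta(X')$. Then $\calK'\subseteq\calK$, and $\eta(\calK)\ge d$ by induction.

Let $\sigma$ be an acyclic set of at least two options, all owned by $u$. Let $\calK_\sigma$ be the complex of sets $\rho$ that contain no option of $u$ and satisfy $\sigma\cup\rho\in\calK$. Form a choice system on $X\setminus\{u\}$ by discarding the options of $u$ and replacing $u$, in every target set containing it, by $\bigcup_{e\in\sigma}\tau(e)$. A set $\rho$ is acyclic in the new system exactly when $\sigma\cup\rho$ is acyclic in the old one. Thus $\calK_\sigma$ is the complex $\Delta(X'\setminus\{u\})$ of the new system. The hypotheses of the lemma hold for this system and $G-u$, so $\eta(\calK_\sigma)\ge d-1$.

We pass from $\calK'$ to $\calK$ by taking the sets $\sigma$ in order of increasing size and adding all faces $\sigma\cup\rho$ with $\rho\in\calK_\sigma$. The relative chain complex of the step for $\sigma$ is the augmented chain complex of $\calK_\sigma$, shifted up by $|\sigma|\ge2$. Its homology vanishes in all degrees at most $d-1$. Consequently $H_i(\calK,\calK';\mathbb Q)=0$ for $i\le d-1$. The long exact sequence of the pair gives $\widetilde H_i(\calK';\mathbb Q)\cong\widetilde H_i(\calK;\mathbb Q)=0$ for $i\le d-2$, as required.
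\end{proof}

In the next lemma a loop counts as a cycle. Note that $|R|$ does not appear in the connectivity requirement.

\begin{lemma}\label{lem:factor}
Let $D^*$ be a digraph with vertex set $V_0\dcup S\dcup R$ that has a loop at every vertex of $R$ and no other loops. Suppose that $\al(D^*[V_0])\le a$, that $k\ge|S|+a$, and that the following hold.
\begin{enumerate}
\item[\textup{(i)}] $D^*[V_0]$ is $k$-strong, and every vertex of $S\cup R$ is $k$-attached to $V_0$.
\item[\textup{(ii)}] Every independent set $I\subseteq V_0$ has at least $|I|$ outneighbours in $S\cup R$.
\end{enumerate}
Then $D^*$ has a cycle factor in which every cycle meets $S\cup R$.
\end{lemma}

\begin{proof}
Let $\calK$ be the complex whose faces are the sets of arcs that have distinct tails and contain no cycle lying inside $V_0$. Partition the arcs according to their heads. A face with one arc from each class is a cycle factor of the required kind, so it suffices to check the condition of Theorem~\ref{thm:hall}.

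Fix a nonempty set $Y\subseteq V(D^*)$. Let $\calK_Y$ be the subcomplex induced by the arcs with head in $Y$, and put
\[
Y_0=Y\cap V_0,\qquad X=Y_0\cup N^-(Y),\qquad Z=(X\cap V_0)\setminus Y_0 .
\]
Regard each arc $uv$ with $v\in Y$ as an option owned by $u$. Give it the target set $\{v\}$ if $u,v\in Y_0$, and the empty target set otherwise. For this choice system on $X$ we have $\calK_Y=\Delta(X)$. The elements with no free option form the set
\[
X_0=\{u\in Y_0:\ u\text{ has no outneighbour in }Y\setminus V_0\}.
\]
Lemma~\ref{lem:choice}, applied with $G=D^*[X_0]$, gives
\begin{equation}\label{eq:eta}
\eta(\calK_Y)\ge|X|-\al(D^*[X_0]).
\end{equation}
We must show that the right-hand side is at least $|Y|$.

The loops ensure that $Y\cap R\subseteq X$. If $Y\subseteq R$, then $X_0=\emptyset$ and we are done. If $|Z|\ge|S|+a$, then the right-hand side of \eqref{eq:eta} is at least
\[
|Y_0|+|Y\cap R|+|Z|-a\ge|Y_0|+|Y\cap R|+|S|\ge|Y|.
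\]
By (i), this covers the case in which $Y$ meets $S$ and $Y_0=\emptyset$.

It remains to treat the case $Y_0\ne\emptyset$ and $|Z|<|S|+a\le k$. No arc goes from $V_0\setminus X$ to $Y_0$, and $D^*[V_0]$ is $k$-strong, so $V_0=Y_0\cup Z$. Each vertex of $S\cup R$ has more than $|Z|$ outneighbours in $V_0$, and so has one in $Y_0$. Thus $X=V(D^*)$. By (ii), an independent set $I\subseteq X_0$ has at least $|I|$ outneighbours in $S\cup R$. None of them lies in $Y$, by the definition of $X_0$. Hence $\al(D^*[X_0])\le|X\setminus Y|$, and \eqref{eq:eta} gives $\eta(\calK_Y)\ge|Y|$.
\end{proof}

\section{A network of switches}\label{sec:network}

Throughout this section $D$ is a digraph with $\al(D)\le a$. A \emph{switch} is a pair $\{xy,x'y'\}$ of vertex-disjoint arcs such that $xy'$ and $x'y$ are also arcs. A \emph{network} is a path system together with a family of switches whose arcs lie on its paths, no arc belonging to two of the switches. Form the graph whose vertices are the paths and in which each switch joins the paths containing its two arcs. The \emph{components} of the network are those of this graph, and the network is \emph{connected} if it has at most one.

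\begin{lemma}\label{lem:merge}
Suppose that a cycle factor of $D$ contains all paths of a connected network, and that each of its cycles contains one of these paths. Then $D$ has a Hamilton cycle containing every arc of the factor that lies in none of the network's switches.
\end{lemma}

\begin{proof}
The switches form the edges of a connected multigraph on the cycles of the factor. Take a spanning tree. For each of its switches $\{xy,x'y'\}$ in turn, replace $xy$ and $x'y'$ by $xy'$ and $x'y$. At that moment both arcs are still present and lie on different cycles, so the replacement merges two cycles.
\end{proof}

\begin{lemma}\label{lem:join}
Let $u_1,\dots,u_{5a}$ be distinct vertices outside a set $X$, each with at least $8a$ outneighbours in $X$. For some $i\ne j$ there are disjoint paths of length $1$ or $2$ that start at $u_i$ and $u_j$, have all their other vertices in $X$, and whose last arcs form a switch.
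\end{lemma}

We call such a pair of paths a \emph{join} of $u_i$ and $u_j$. It uses at most four vertices of $X$. The lemma also holds with all arcs reversed.

\begin{proof}
If two of the $u_i$ have two common outneighbours in $X$, we are done. Otherwise there are disjoint sets $X_i\subseteq N^+(u_i)\cap X$, each of size $q=3a$. Their union $X'$ has $15a^2$ vertices. Call an arc \emph{crossing} if it joins two different sets $X_i$.

By Theorem~\ref{thm:turan}(i), every transversal of the sets $X_i$ spans at least $10a$ arcs. Averaging over transversals gives at least $10aq^2$ crossing arcs. So a vertex of $X'$ is the head of at least $2q$ crossing arcs on average. If $y$ is the head of $d$ crossing arcs, then at least $d(d-q)$ ordered pairs of their tails lie in different sets $X_i$. By convexity, these numbers sum to at least $2q^2|X'|>|X'|^2$.

Hence some $x\in X_i$ and $x'\in X_j$ with $i\ne j$ have two common outneighbours $y,y'\in X'$. The paths $u_ixy$ and $u_jx'y'$ are as required.
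\end{proof}

\begin{lemma}\label{lem:network}
Let $\calP$ be a path system, put $p=a+|\calP|$, and let $Q\subseteq V(D)\setminus V(\calP)$. Suppose that $D[Q]$ is $3000p$-strong and that every path of $\calP$ is $3000p$-attached to $Q$. Then there is a connected network $\calN$ such that
\begin{enumerate}
\item[\textup{(i)}] every path of $\calP$ is an initial segment of a path of $\calN$;
\item[\textup{(ii)}] $V(\calN)\setminus V(\calP)$ is a subset of $Q$ of size at most $1500p$;
\item[\textup{(iii)}] no switch of $\calN$ contains an arc of $\calP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with $\calN=\calP$ and enlarge it in steps. Some vertices of $Q$ will be marked as \emph{used}, including all those of $\calN$. The others are \emph{available}. We shall see that at most $1550p$ vertices are ever used. Then the available vertices induce a strongly connected digraph, and every vertex of $Q$ and every path of $\calN$ is $1450p$-attached to them. This leaves room for all the applications of Lemma~\ref{lem:join} below.

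\smallskip
\emph{Nodes.} To \emph{branch} at the last vertex $u$ of a path, choose $5a$ available outneighbours of $u$ and find a join of two of them. Append one path of the join to $u$, keep the other as a new path, and record the switch. This adds at most six vertices.

An \emph{out-node} at an available vertex $v$ is obtained from the one-vertex path $v$ by branching three times. Its four last vertices are its \emph{ports}.

To obtain an \emph{in-node} at $v$, apply the reversed Lemma~\ref{lem:join} to $5a$ available inneighbours of $v$. This gives two paths that end at inneighbours of $v$ and whose first arcs form a switch. Append $v$ to one of them, and then branch three times at last vertices other than $v$. The four last vertices other than $v$ are the ports.

Either kind of node is a connected network with at most $25$ vertices. It can be chosen to avoid any given $60$ available vertices other than $v$.

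\smallskip
\emph{Links and mergers.} An \emph{extension} of $\calN$ uses available vertices to prolong old paths beyond their last vertices and to form new paths. It may also add switches consisting of new arcs.

A \emph{link} is an extension with at most $30$ new vertices that prolongs exactly one old path and places all new paths in the component of that path. This component is the \emph{target} of the link. The link is an \emph{out-link at $v$} if $v$ is the first vertex of a new path, and an \emph{in-link at $v$} if $v$ is the last vertex of a new path. When we speak of the vertices of a link, we mean its new vertices.

A \emph{merger} is an extension with at most $60$ new vertices that prolongs exactly two old paths, from different components, and places them and all new paths in one component.

\smallskip
\emph{The procedure.} While $\calN$ is not connected, perform the first of the following steps that applies.
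\begin{enumerate}
\item[(1)] Suppose that there are an available vertex $v$ and a set $F\not\ni v$ of at most $60$ available vertices such that no out-link (respectively, no in-link) at $v$ avoids $F$. Add an out-node (respectively, an in-node) at $v$ that avoids $F$, as a new component. Mark its vertices and those of $F$ as used.
\item[(2)] Perform a merger, and mark its new vertices as used.
\end{enumerate}

\begin{claim}\label{cl:merger}
If $\calN$ is not connected and step \textup{(1)} does not apply, then there is a merger.
\end{claim}

\begin{proof}
Suppose not. Consider an in-link at $x$ and an out-link at $y$. Assume either that $x=y$ and the links share only this vertex, or that $xy$ is an arc and the links are disjoint. Then they have the same target. Otherwise, concatenating the path ending at $x$ with the path starting at $y$ would combine them into a merger.

For each available vertex $v$, fix an out-link $O_v$ at $v$ and call its target $\lambda(v)$. Since (1) does not apply, there is an in-link $I_v$ at $v$ that meets $O_v$ only in $v$. Its target is also $\lambda(v)$.

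Let $xy$ be an arc between available vertices. Choose an in-link $I$ at $x$ that avoids $y$ and meets $O_x$ only in $x$. Its target is $\lambda(x)$. Then choose an out-link $O$ at $y$ that avoids $I$ and meets $I_y$ only in $y$. Its target is $\lambda(y)$. Comparing $I$ and $O$ gives $\lambda(x)=\lambda(y)$. As the available vertices induce a strongly connected digraph, $\lambda$ is constant.

Now take a path of $\calN$ in a component other than the value of $\lambda$. Its last vertex $u$ has an available outneighbour $v$. The link $O_v$ and the arc $uv$ form a merger, a contradiction.
\end{proof}

Call a port \emph{open} if it is still the last vertex of a path of $\calN$.

\begin{claim}\label{cl:open}
At any time, fewer than $5a$ of the nodes added so far have an open port.
\end{claim}

\begin{proof}
Otherwise Lemma~\ref{lem:join} gives a join, through available vertices, of open ports of two different nodes. Suppose that the later of these nodes was added because of the pair $(v,F)$. Just before that step, the port of the earlier node was open. Moreover, the vertices of the later node and the new vertices of the join were all available and outside $F$. So the later node together with the join was a link at $v$ of the relevant kind, with at most $29$ vertices and avoiding $F$. This contradicts the condition in step (1).
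\end{proof}

Suppose that $\nu$ nodes have been added and $\mu$ mergers performed. Counting components gives $\mu\le|\calP|+\nu$. A node has four ports and a merger closes at most two, so Claim~\ref{cl:open} gives $\nu\le5a+\mu/2$. Hence $\nu\le10a+|\calP|$ and $\mu\le10a+2|\calP|$. The number of used vertices is therefore at most
\[
85\nu+60\mu\le1450p .
\]
One further step uses at most $85$ vertices. So the bound $1550p$ assumed above holds after that step, and the estimate can be repeated. The bound $1450p$ thus persists by induction. In particular the procedure ends, and by Claim~\ref{cl:merger} it ends with a connected network. Properties (i)--(iii) hold by construction.
\end{proof}

\section{Ladders on critical vertices}\label{sec:ladders}

A \emph{ladder} with $m$ rungs consists of a path $x_0x_1\cdots x_m$, its \emph{spine}, and arcs $t_1s_1,\dots,t_ms_m$, its \emph{rungs}. All $3m+1$ vertices are distinct, and
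\[
x_{i-1}t_i,\quad x_{i-1}s_i,\quad t_ix_i,\quad s_ix_i
\]
are arcs for every $i$. The vertices $t_i$ are its \emph{entries}. A rung can be used in two ways. It can be inserted into the spine, replacing $x_{i-1}x_i$ by $x_{i-1}t_is_ix_i$. It also forms a switch with $x_{i-1}x_i$.

Throughout this section, $H$ is an $h$-strong digraph with $\al(H)\le a$, where $2\le a<h$.

Let $K$ be a positive integer. An arc $uv$ has \emph{$K$-type~$1$} if $u\in A$ and $v\in Z$ for some minimal separation $(A,Z,B)$ of $H$ of order at most $K$. It has \emph{$K$-type~$2$} if $u\in Z$ and $v\in B$ for some such separation. It is \emph{$K$-regular} if it has neither type. The following is immediate from the definition.
\begin{quote}
$(\ast)$ For every minimal separation $(A,Z,B)$ of order at most $K$, a walk along $K$-regular arcs visits the parts in the order $B,Z,A$, possibly skipping some, and never returns to a part it has left.
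\end{quote}
Put $b(K)=a(2K+1)^2$.

\begin{lemma}\label{lem:regular}
Every vertex is the tail of at most $b(K)$ arcs of $K$-type~$1$ and the head of at most $b(K)$ arcs of $K$-type~$2$.
\end{lemma}

\begin{proof}
By reversing all arcs, it suffices to prove the first assertion. Let $X$ be the set of heads of the arcs of $K$-type~$1$ leaving $u$. For each $x\in X$, fix a minimal separation $(A_x,Z_x,B_x)$ of order at most $K$ with $u\in A_x$ and $x\in Z_x$. Fix also an outneighbour $y_x\in B_x$ of $x$. Since $u\in A_x$, we have $X\subseteq A_x\cup Z_x$.

Apply Theorem~\ref{thm:turan}(i) to the digraph on $X$ that has an arc from $x$ to each other vertex of $X\cap Z_x$. We obtain $X'\subseteq X$ with $|X'|\ge|X|/(2K+1)$ such that $x'\in A_x$ for all distinct $x,x'\in X'$. For such a pair, $y_{x'}\notin B_x$. In particular, the vertices $y_x$ with $x\in X'$ are distinct, and each $Z_x$ contains at most $K$ of them.

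A second application of Theorem~\ref{thm:turan}(i) gives $X''\subseteq X'$ with $|X''|\ge|X'|/(2K+1)$ such that $y_{x'}\notin Z_x$ for all distinct $x,x'\in X''$. For such a pair, $y_{x'}\in A_x$ and $y_x\in B_x$, so there is no arc from $y_{x'}$ to $y_x$. Hence $\{y_x:x\in X''\}$ is independent, and $|X|\le a(2K+1)^2$.
\end{proof}

\begin{lemma}\label{lem:ladder}
Let $K\ge h$ and $m\ge1$, and put
\[
M=2Ka\,(4b(K)+1)\binom{a+3}{3}(m+1).
\]
Every set $X$ of at least $M$ critical vertices contains a ladder with $m$ rungs that has at most one vertex in $Z$ for every minimal separation $(A,Z,B)$ of order at most $K$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:regular}, a set $I$ spanning no $K$-regular arc spans at most $2b(K)|I|$ arcs. Theorem~\ref{thm:turan}(i) then gives $|I|\le a(4b(K)+1)$. Apply Theorem~\ref{thm:GM} to the digraph of $K$-regular arcs on $X$. It gives a path $v_1v_2\cdots v_{2Kn}$ of $K$-regular arcs in $X$, where $n=\binom{a+3}{3}(m+1)$. Let
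\[
X'=\{v_{2K},v_{4K},\dots,v_{2Kn}\},
\]
ordered as on the path. For any minimal separation of order at most $K$, the vertices of the path in $Z$ are consecutive by $(\ast)$, and there are at most $K$ of them. Hence $|X'\cap Z|\le1$.

We claim that every arc inside $X'$ points forwards. Let $v_i,v_j\in X'$ with $i<j$. The vertex $v_{i+K}$ is critical, so it lies in $Z$ for a minimal separation $(A,Z,B)$ of order $h\le K$. Neither $v_i$ nor $v_j$ lies in $Z$, since both are at distance at least $K$ from $v_{i+K}$ along the path. By $(\ast)$, $v_i\in B$ and $v_j\in A$. So there is no arc from $v_j$ to $v_i$.

Define an auxiliary digraph on $X'$ with an arc $xy$ whenever there are $t,s\in X'$ such that $x<t<s<y$ and these four vertices are pairwise adjacent in $H$. By Theorem~\ref{thm:turan}(ii), its independence number is less than $\binom{a+3}{3}$. By Theorem~\ref{thm:GM}, it contains a path $x_0x_1\cdots x_m$. The vertices $t_i,s_i$ witnessing the arc $x_{i-1}x_i$ lie strictly between $x_{i-1}$ and $x_i$, so all these vertices are distinct. Since all arcs point forwards, they form a ladder inside $X'$.
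\end{proof}

\begin{lemma}\label{lem:reservoir}
There is an absolute constant $c\ge3$ with the following property. For every set $Y$ of critical vertices of $H$, there are at most $a$ disjoint ladders in $H[Y]$ such that, if $U$ is the set of all their vertices, then
\begin{enumerate}
\item[\textup{(i)}] $H-U$ is $(h-a)$-strong, and every vertex of $H$ is $(h-a)$-attached to $V(H)\setminus U$;
\item[\textup{(ii)}] all but at most $h^c$ vertices of $Y$ have at least $a$ outneighbours among the entries of the ladders.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
m=a\,(a+b(h)),\qquad K=h+a(3m+1),
\]
and let $M$ be as in Lemma~\ref{lem:ladder}. Since $a<h$, the numbers $b(h)$, $m$, $K$ and $M$ are bounded by fixed polynomials in $h$. We shall use $h$-regular arcs to decide where to place the ladders, and $K$-regular arcs, through Lemma~\ref{lem:ladder}, to build them.

We construct sets $Y=Y_0\supseteq Y_1\supseteq\cdots$, stopping as soon as one has fewer than $M$ vertices. Suppose that $|Y_{i-1}|\ge M$, and consider the digraph of $h$-regular arcs on $Y_{i-1}$. Each of its vertices lies in $Z$ for a minimal separation of $H$ of order $h$. By $(\ast)$, the whole strong component of that vertex lies in $Z$. So every strong component has at most $h$ vertices.

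Taking the last few components in an acyclic ordering, we obtain a set $X_i\subseteq Y_{i-1}$ with $M\le|X_i|\le M+h$ such that no $h$-regular arc goes from $X_i$ to $Y_{i-1}\setminus X_i$. Choose a ladder with $m$ rungs in $X_i$ by Lemma~\ref{lem:ladder}, and let $J_i$ be its set of entries. Obtain $Y_i$ from $Y_{i-1}$ by removing
\begin{enumerate}
\item[(a)] the vertices of $X_i$;
\item[(b)] the heads of all arcs of $h$-type~$1$ with tail in $X_i$;
\item[(c)] the vertices with at least $a$ outneighbours in $J_i$.
\end{enumerate}

\begin{claim}\label{cl:drop}
$\al(H[Y_i])<\al(H[Y_{i-1}])$.
\end{claim}

\begin{proof}
Let $v\in Y_i$. An arc from $J_i$ to $v$ is not $h$-regular, by the choice of $X_i$. By (b), it does not have $h$-type~$1$. So it has $h$-type~$2$, and by Lemma~\ref{lem:regular} there are at most $b(h)$ such arcs. Together with (c), this shows that $v$ is adjacent to fewer than $a+b(h)$ vertices of $J_i$. Since $|J_i|=a(a+b(h))$, every independent subset of $Y_i$ can be enlarged by a vertex of $J_i$.
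\end{proof}

By Claim~\ref{cl:drop}, at most $a$ ladders are chosen. They are disjoint by (a). A vertex of $Y$ with fewer than $a$ outneighbours among the entries either survives to the end or is removed under (a) or (b). The number of such vertices is at most $M+a(M+h)(1+b(h))$. This is at most $h^c$ for a suitable absolute constant $c$, which proves (ii).

For (i) we may assume that $U\ne\emptyset$. We have $|U|\le K-h$ and $|V(H)|\ge M>K$, so $|V(H)\setminus U|>h$. We claim that every separation $(A,Z,B)$ of $H$ satisfies
\begin{equation}\label{eq:thin}
|Z\setminus U|\ge h-a .
\end{equation}
Suppose that one does not. Making it minimal only shrinks $Z$, so we may assume that it is minimal. Its order is at most $h+|U|\le K$, so each ladder has at most one vertex in $Z$. Then $|Z|<(h-a)+a=h$, a contradiction.

A separation of $H-U$ becomes a separation of $H$ when $U$ is added to its middle part. So \eqref{eq:thin} shows that $H-U$ is $(h-a)$-strong. Finally, let $v\in V(H)$. If some other vertex is not an outneighbour of $v$, apply \eqref{eq:thin} with $A=\{v\}$ and $Z=N^+(v)$. If there is no such vertex, then $v$ has at least $|V(H)\setminus U|-1\ge h$ outneighbours outside $U$. The argument for inneighbours is the same.
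\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We first reduce to a subdigraph in which almost all vertices are critical.

\begin{lemma}\label{lem:core}
Let $h\ge\max\{3,a+r\}$, and let $D$ be an $(h+2r)$-strong digraph with $\al(D)\le a$. Let $\calF$ be a path system with at most $r$ arcs and no one-vertex path. Then there are a path system $\calL$ with $|\calL|\le a$, a partition
\[
V(D)=Q\dcup V(\calF)\dcup V(\calL),
\]
and a set $W\subseteq Q$ with $|W|\le h^3$, such that
\begin{enumerate}
\item[\textup{(i)}] $D[Q]$ is $h$-strong, and every vertex of $Q\setminus W$ is critical in $D[Q]$;
\item[\textup{(ii)}] every path of $\calF\cup\calL$ is $h$-attached to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the partitions as above in which $|\calL|\le a$, the digraph $D[Q]$ is $h$-strong, and every path of $\calF\cup\calL$ is $h$-attached to $Q$. Since $|V(\calF)|\le2r$, one such partition has $\calL=\emptyset$. Choose one with $|Q|$ minimum.

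If $|Q|=h+1$, take $W=Q$. Otherwise let $W\subseteq Q$ consist of $h$ inneighbours of the first vertex and $h$ outneighbours of the last vertex of each path of $\calF\cup\calL$. Then (ii) holds and $|W|\le2(a+r)h\le h^3$.

Suppose that some $v\in Q\setminus W$ is not critical. Then $D[Q]-v$ is $h$-strong. Move $v$ from $Q$ to $\calL$ as a one-vertex path. All paths, including the new one, are $h$-attached to $Q\setminus\{v\}$. If $\calL$ now has $a+1$ paths, apply Theorem~\ref{thm:GM} in $D[V(\calL)]$ to reduce their number to $a$. This creates no new first or last vertex, so the paths remain $h$-attached. We have contradicted the minimality of $|Q|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Let $c$ be the constant of Lemma~\ref{lem:reservoir}. Put $h=\lceil C_0(a\log a+r)\rceil$, where the absolute constant $C_0$ is large enough that
\begin{equation}\label{eq:h}
r+3a+10^4(c+1)\,a\log h\le 10^{-4}h .
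\end{equation}
This is possible because $a\log h=a\log a+a\log(h/a)$ and $h/a\ge C_0\log2$. Let $C=C_0+3$, so that $D$ is $(h+2r)$-strong. Let $\calF$ be the prescribed family of paths. We may assume that it has no one-vertex path.

\smallskip
\emph{Choosing the paths.} Take $Q$, $\calL$ and $W$ from Lemma~\ref{lem:core}. Apply Lemma~\ref{lem:reservoir} with $H=D[Q]$ and $Y=Q\setminus W$. We obtain at most $a$ ladders, with vertex set $U\subseteq Q\setminus W$. Let $R$ be the set of their rungs.

Let $E$ be the set of vertices of $Q\setminus U$ that have fewer than $a$ outneighbours among the entries. Then $|E|\le h^3+h^c\le h^{c+1}$. Lemma~\ref{lem:dominate}, applied to $D[E]$, gives a set $T\subseteq E$ with $|T|\le10^4(c+1)a\log h$.

\begin{claim}\label{cl:hall}
Every independent set $I\subseteq Q\setminus(U\cup T)$ has at least $|I|$ outneighbours that are entries or belong to $T$.
\end{claim}

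\begin{proof}
If $I\subseteq E$, this holds by the choice of $T$. Otherwise a single vertex of $I$ has at least $a\ge|I|$ outneighbours among the entries.
\end{proof}

Let $\calP$ consist of the paths of $\calF$ and $\calL$, the spines of the ladders, and the vertices of $T$ as one-vertex paths. Put $p=a+|\calP|$ and $Q'=Q\setminus(U\cup T)$. By \eqref{eq:h},
\[
a+|T|\le p\le r+3a+|T|\le10^{-4}h .
\]
By Lemma~\ref{lem:reservoir}(i), $D[Q']$ is $(h-p)$-strong and every vertex of $Q$ is $(h-p)$-attached to $Q'$. The paths of $\calF\cup\calL$ are also $(h-p)$-attached to $Q'$, by Lemma~\ref{lem:core}(ii) and because $W\cap U=\emptyset$.

Since $h-p\ge3000p$, Lemma~\ref{lem:network} extends $\calP$ to a connected network $\calN$, using at most $1500p$ vertices of $Q'$. Let $S$ be the set of paths of $\calN$, and put $V_0=Q'\setminus V(\calN)$ and $k=h-1501p$. Then
\[
|S|+a\le p+1500p\le k .
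\]
Moreover, $D[V_0]$ is $k$-strong, and every path of $\calN$ and every rung is $k$-attached to $V_0$. The set $V_0$, the paths of $\calN$ and the rungs partition $V(D)$.

\smallskip
\emph{The cycle factor.} Define a digraph $D^*$ on $V_0\dcup S\dcup R$ as follows. Keep the arcs of $D[V_0]$. For $v\in V_0$ and $P\in S\cup R$, include the arc $vP$ if $v$ sends an arc to the first vertex of $P$, and the arc $Pv$ if the last vertex of $P$ sends an arc to $v$. Add a loop at every rung.

Condition (i) of Lemma~\ref{lem:factor} has just been checked. Each vertex of $T$ is the first vertex of a path of $\calN$, by Lemma~\ref{lem:network}(i), and each entry is the first vertex of a rung. So Claim~\ref{cl:hall} gives condition (ii). Hence $D^*$ has a cycle factor in which every cycle meets $S\cup R$.

Call a rung \emph{idle} if this factor uses its loop, and \emph{active} otherwise. Expand every cycle other than these loops to a cycle of $D$, replacing each vertex of $S\cup R$ by the corresponding path. The resulting cycles are disjoint and cover all of $D$ except the idle rungs. Each of them contains a path of $\calN$ or an active rung.

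\smallskip
\emph{Merging the cycles.} Insert each idle rung into its own arc of the spine. This gives a cycle factor of $D$. The insertions disturb no switch of $\calN$, by Lemma~\ref{lem:network}(iii), so we may regard the lengthened paths as the paths of $\calN$.

Next add each active rung to $\calN$ as a new path, together with the switch that it forms with its own arc of the spine. That arc is still present and belongs to no other switch. The enlarged network is connected, the cycle factor contains all its paths, and every cycle contains one of them. Lemma~\ref{lem:merge} now gives a Hamilton cycle of $D$. The arcs of $\calF$ belong to the factor and to no switch, so they lie on this cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound is the case $r=0$ of Theorem~\ref{thm:forest}, and the lower bound is \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:connected}]
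Take $C'=2C$, where $C$ is the constant of Theorem~\ref{thm:forest}. Add the arc $yx$ to $D$ if it is absent. This neither increases $\al$ nor decreases $\kappa$. Since $a\log a\ge1$, Theorem~\ref{thm:forest} applies with $r=1$ and gives a Hamilton cycle through $yx$. Deleting this arc leaves a Hamilton path of $D$ from $x$ to $y$.
\end{proof}

\end{document}
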